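\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,latexsym}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\hh}{\hat{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\den}{\operatorname{den}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\im}{\operatorname{Im}}

\newenvironment{Proof}{\par\noindent{\sc Proof:}}{\hspace*{\fill}\nobreak$\Box$\par\medskip}
\newenvironment{ProofOf}[1]{\par\noindent{\sc Proof of #1:}}{\hspace*{\fill}\nobreak$\Box$\par\medskip}

\newtheorem{Proposition}{Proposition}[section]
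\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}

\begin{document}

\title{Counting Rational Points on Genus One Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}{\footnotesize
Let $C$ be a smooth projective curve of genus one and degree $n$ over $\Q$. The determinant method shows that $C$ has $O(B^{2/n+\eps})$ rational points of height at most $B$, uniformly in $C$, and only small improvements of this exponent were known. We replace it by $0.507$ for plane cubics, by $0.377$ for intersections of two quadrics, and by $1.7/n$ in general. One step in the proof is a new bound for $2$-Selmer groups: the $2$-Selmer group of $y^2=x^3+a_4x+a_6$ has order $O(\max(|a_4|^3,a_6^2)^{23/96+\eps})$.}
\end{abstract}

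\section{Introduction}
\label{sec:intro}

Let $C$ be a smooth curve of genus one and degree $n$ in a projective space over $\Q$. The height of a rational point is the largest absolute value of its coordinates, when these are chosen to be coprime integers. We write $N(C,B)$ for the number of points of $C(\Q)$ of height at most $B$. For a fixed curve, $N(C,B)$ grows at most like a power of $\log B$. When one counts points on a variety by slicing it into curves, however, the curves vary with $B$. One then needs bounds which do not depend on $C$.

We call $C$ a {\em genus one normal curve} if it is embedded in $\PP^{n-1}$ by a complete linear system. For $n=3$ these are the smooth plane cubics, and for $n=4$ they are the smooth intersections of two quadrics in $\PP^3$.

Building on the determinant method of Bombieri and Pila \cite{BP}, Heath-Brown \cite{HB02} proved the uniform bound $O_{n,\eps}(B^{2/n+\eps})$ for irreducible curves of degree $n$ in $\PP^2$ and $\PP^3$. The exponent is sharp for rational curves. For smooth cubics one expects $O_\eps(B^\eps)$. This is known if the rank of an elliptic curve is $o(\log(\text{conductor}))$, as it would be under the Birch--Swinnerton-Dyer conjecture and the Generalised Riemann Hypothesis, see \cite{HB98} and \cite{HBT}.

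Unconditionally, Ellenberg and Venkatesh \cite{EV} showed that $2/n$ can be lowered by a small amount for plane curves of positive genus. For smooth cubics, Heath-Brown and Testa \cite{HBT} combined the determinant method with a $2$-descent and obtained every exponent larger than $2/3-1/110=0.6575\ldots$. Inserting the rank bound of \cite{BST} into their argument gives $0.651$. Tran \cite{Tran} applied this approach to intersections of two quadrics. We will prove that
$$N(C,B)\ll B^{0.507}\ \ (n=3),\qquad N(C,B)\ll B^{0.377}\ \ (n=4)$$
for genus one normal curves, with absolute implied constants, and that $N(C,B)\ll_n B^{1.7/n}$ for all smooth curves of genus one, see Theorem \ref{thm:points}.

The exponents depend on an upper bound for the rank of the Jacobian. Let
\begin{equation}\label{eq:weier}
E:y^2=x^3+a_4x+a_6,\qquad a_4,a_6\in\Z,
\end{equation}
be an elliptic curve, and let $\Delta$ be the discriminant of this equation. We set
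$$H=\max(2,|a_4|^{1/4},|a_6|^{1/6}),\qquad L=\log H,$$
so that $\Delta\ll H^{12}$. Bhargava, Shankar, Taniguchi, Thorne, Tsimerman and Zhao \cite{BST} proved that $\#\Sel_2(E)\ll|\Delta|^{0.2785}\ll H^{3.342}$. In Theorem \ref{thm:selmer} we show that $\#\Sel_2(E)\ll_\eps H^{2.875+\eps}$, which is stronger whenever $|\Delta|>H^{10.4}$.

In \S\ref{sec:cells} we divide the points of $E$, and of its quadratic twists, into {\em cells}, according to the components of the special fibers that they meet and to their position in $E(\C)$. Points of one cell are far apart in the Mordell--Weil lattice. This use of local heights is in the spirit of \cite{HS}. In \S\ref{sec:spheres} we count the points of a cell in a ball. Here we follow Helfgott and Venkatesh \cite{HV}, who introduced the idea of subdividing a set of points before applying the sphere packing bound of \cite{KL}.

In \S\ref{sec:selmer} we bound the Selmer group. As in \cite{BST}, the classes to be counted give small points on auxiliary curves with the same $2$-torsion, and the ranks of these curves are in turn bounded by the number of classes. The new ingredient is a gap principle between points on {\em different} twists which represent the same class, see Lemma \ref{lem:gap}. In \S\ref{sec:points} we show that a large part of the points counted by $N(C,B)$ lies in one cell and in one small ball, whether or not the equations of $C$ are minimal. The proof is completed in \S\ref{sec:proof}.

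We do not reach the expected bound $O_\eps(B^\eps)$, which remains open. Our exponents are not optimised. In particular we make no use of the recent improvements of the bound of \cite{KL}, for which see \cite{Salmon}.

\section{Cells on elliptic curves}
\label{sec:cells}

Let $E$ be given by (\ref{eq:weier}). We fix an embedding $\Qbar\to\Qbar_v$ for each place $v$ of $\Q$. Implied constants in this section are absolute unless indicated. Throughout the paper we use the divisor bound, and Rankin's estimate that only $X^{o(1)}$ positive integers up to $X$ are composed of primes dividing a given positive integer of size at most $X$.

\subsection{Local heights}

Let $\lambda_v$ be the N\'eron local height of (\cite{Sil}, Chapter VI), plus the constant $\frac1{12}\log|\Delta|_v$. It is an even function on $E(\Qbar_v)\setminus\{0\}$, and $\lambda_v(2P)=4\lambda_v(P)-\log|2y(P)|_v$. The canonical height $\hh(P)$ of a point $P\ne0$ is the average of $\sum_v\lambda_v$ over the conjugates of $P$. We give $E(\Qbar)\otimes\RR$ the Euclidean norm defined by $\|P\|^2=2\hh(P)$.

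Write $E(\C)\cong\C/(\Z+\tau\Z)$ with $\tau$ in the standard fundamental domain, and let $d$ be the distance induced from $\C$. Let $E^0(\Qbar_p)$ be the group of points with non-singular reduction on the model (\ref{eq:weier}).

\begin{Lemma}
\label{lem:local}
The following statements hold.
\begin{itemize}
\item[(i)] $\lambda_p(P)\le\frac12\log^+|x(P)|_p$, with equality if $P\in E^0(\Qbar_p)$.
\item[(ii)] $\lambda_\infty(P)\le\frac12\log\max(|x(P)|,H^2)+O(1)$.
\item[(iii)] $\lambda_\infty(P)\le L+\log^+(1/d(P,0))+O(1)$. The two sides differ by $O(1)$ if $d(P,0)\le1$.
\item[(iv)] Let $Y\ge1$. The points of $E(\C)$ with $x\in\RR\cup\{\infty\}$ are covered by $O(YL)$ geodesic arcs of length $1/Y$. Those within distance $1/Y$ of a given point are covered by $O(1)$ such arcs.
\end{itemize}
\end{Lemma}
\begin{Proof}
Let $g_p=\frac12\log^+|x|_p$ and $g_\infty=\frac12\log\max(|x|,H^2)$. The duplication formula gives $g_v(2P)\le4g_v(P)-\log|2y(P)|_v+c_v$, where $c_p=0$ and $c_\infty=O(1)$. The bounded function $\lambda_v-g_v$ therefore has supremum at most $c_v/3$. This proves the inequalities in $(i)$ and $(ii)$. The equality in $(i)$ is (\cite{Sil}, Chapter VI, Theorem 4.1).

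$(iii)$ Represent $\pm P$ by $z$ with $0\le\im z\le\frac12\im\tau$. The product expansion (\cite{Sil}, Chapter VI, Theorem 3.4) gives
$$\lambda_\infty(P)=\frac{\log|\Delta|}{12}+\frac{\pi\im\tau}{6}-\pi\im z\Big(1-\frac{\im z}{\im\tau}\Big)-\log|1-e^{2\pi iz}|+O(1).$$
We have $|\Delta|e^{2\pi\im\tau}\asymp|\Delta|\max(1,|j|)\asymp H^{12}$. Hence the first two terms add up to $L+O(1)$, and $\im\tau\ll L$. The third term is at most $0$, and is $O(1)$ if $d(P,0)\le1$. The fourth is $\log^+(1/d(P,0))+O(1)$.

$(iv)$ These are the points with $\overline{P}=\pm P$, and they form at most four closed geodesics. Their inverse image in $\C$ consists of two families of parallel lines. In each family the spacing is half the length of a period, so it is at least $1/2$. Thus the geodesics have total length at most $4\im\tau$, and both claims follow.
\end{Proof}

\subsection{Components and cells}

We call (\ref{eq:weier}) {\em quasi-minimal} if no prime satisfies $p^4\mid a_4$ and $p^6\mid a_6$, and {\em twist-minimal} if no prime satisfies $p^2\mid a_4$ and $p^3\mid a_6$.

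For a character $\chi:\Gal(\Qbar/\Q)\to\{\pm1\}$, put
$$E_\chi=\{P\in E(\Qbar):P^g=\chi(g)P\text{ for all }g\in\Gal(\Qbar/\Q)\}.$$
This is the group of rational points of the quadratic twist $E^\chi$. If $P\in E_\chi$ is non-zero, then $x(P)\in\Q$, and we write $\den P$ for its denominator. We set $\den0=0$. By the theory of formal groups, the points of $E_\chi$ with $m\mid\den P$ form a subgroup for each integer $m\ge1$. Let $E_\chi(m)$ consist of those points of this subgroup which lie in $E^0(\Qbar_p)$ for every $p$.

\begin{Definition}
Let $m\ge1$ be an integer and $Y\ge1$ a real number. A {\em cell of type $(m,Y)$} is a subset of some $E_\chi$ which lies in one coset of $E_\chi(m)$, and in one geodesic arc of $E(\C)$ of length $1/Y$. Its {\em weight} is $\log(HY\sqrt m)$.
\end{Definition}

\begin{Lemma}
\label{lem:cells}
The following statements hold.
\begin{itemize}
\item[(i)] If $P\ne Q$ lie in a cell of weight $t$, then $\hh(P-Q)\ge t-O(1)$. Moreover, $\hh(P-Q)\ge\frac12\log\den(P-Q)-O(1)$.
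\item[(ii)] For $u\ge0$, a cell of weight $t$ is a union of $\lceil e^u\rceil$ cells of weight $t+u$.
\item[(iii)] Assume that $E$ is twist-minimal, or that $E$ is quasi-minimal and $\chi=1$. Then $E_\chi(m)$ has index $O_\eps(H^\eps)$ in $\{P\in E_\chi:m\mid\den P\}$.
\end{itemize}
\end{Lemma}
\begin{Proof}
Part $(i)$ follows from Lemma \ref{lem:local} $(i)$ and $(iii)$. For $(ii)$ we cut the arc into pieces.

$(iii)$ If $E$ is twist-minimal, let $K_p$ be the compositum of the quadratic extensions of $\Q_p$. Otherwise let $K_p=\Q_p$. In both cases $E_\chi\subset E(K_p)$. For $p\ge5$ the ramification index of $K_p$ is at most $2$, and the hypothesis implies that (\ref{eq:weier}) is minimal over $K_p$. Hence $[E(K_p):E^0(K_p)]\ll1+v_p(\Delta)$, see (\cite{Sil}, Chapter IV, Corollary 9.2). For $p=2,3$, the equation is obtained from a minimal one by a scaling of bounded valuation. So $E^0(K_p)$ contains a subgroup of bounded index in the formal group of the minimal equation, and the same estimate holds. Therefore
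\begin{equation}\label{eq:components}
\prod_{p\mid\Delta}[E(K_p):E^0(K_p)]\ll_\eps H^\eps,
\end{equation}
which gives the result.
\end{Proof}

\section{Points on spheres}
\label{sec:spheres}

For $0\le c<1$ we set
$$\alpha=\alpha(c)=\frac12\Big(\frac1{\sqrt{1-c^2}}-1\Big),\qquad R(c)=(1+\alpha)\log(1+\alpha)-\alpha\log\alpha,$$
with $R(0)=0$. The polynomial in the next lemma is that of Kabatiansky and Levenshtein \cite{KL}. We go through its construction because we also need its decay near $1$.

\begin{Lemma}
\label{lem:kernel}
Fix $0<c<1$, let $r\to\infty$, and put $k=\lfloor\alpha(c)r\rfloor$. There are a number $s=c+o(1)$ and a polynomial $f$ with $f(1)=1$ such that:
\begin{itemize}
\item[(i)] $\sum_{i,j}f(\langle e_i,e_j\rangle)\ge N^2e^{-(R(c)+o(1))r}$ for all unit vectors $e_1,\ldots,e_N\in\RR^r$.
\item[(ii)] $f(z)\le0$ for $-1\le z\le s$, and $f(z)\le z^{2k-4}$ for $s\le z\le1$.
\end{itemize}
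\end{Lemma}
\begin{Proof}
Let $G_i$ be the Gegenbauer polynomials of the unit sphere in $\RR^r$, with $G_i(1)=1$. We use the following facts from \cite{KL}. The kernels $G_i(\langle\cdot,\cdot\rangle)$ are positive semi-definite, and $G_iG_j$ is a non-negative combination of the $G_l$. The $G_i$ are orthogonal for a probability measure, with $\int G_i^2=1/d_i$, where $d_i$ is the dimension of the space of spherical harmonics of degree $i$. We have $\log d_k=(R(c)+o(1))r$, and the largest zeros of $G_k$ and $G_{k+1}$ tend to $c$.

Let $z_1>\cdots>z_k$ be the zeros of $G_k$, and put $G=G_k+G_{k+1}$. By interlacing, the zeros $y_i$ of $G$ satisfy $y_1>z_1>y_2>\cdots>y_k>z_k>y_{k+1}=-1$. The number $s=y_1$ lies between the largest zeros of $G_k$ and $G_{k+1}$. We take
$$f(z)=\frac{(1-s)G(z)^2}{4(z-s)}.$$
The Christoffel--Darboux formula reads
$$\frac{G(z)}{z-s}=\frac{2k+r-2}{k+r-2}\sum_{i=0}^k\frac{d_iG_i(s)}{d_kG_k(s)}\,G_i(z),$$
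and all the coefficients are positive. Thus $f$ is a non-negative combination of the $G_i$, in which $G_0=1$ has coefficient at least $(1-s)/(4d_k)$. This proves $(i)$.

Clearly $f\le0$ on $[-1,s]$. For $s\le z\le1$ we have
$$f(z)=\frac{z-s}{1-s}\prod_{i=2}^{k+1}\Big(\frac{z-y_i}{1-y_i}\Big)^2\le\prod_{i=2}^{k-1}\Big(\frac{z-z_i}{1-z_i}\Big)^2\le z^{2k-4}.$$
The last step uses $z_{k+1-i}=-z_i$ and $(z^2-z_i^2)/(1-z_i^2)\le z^2$.
\end{Proof}

We will pass from a ball $\|P-Z\|\le\rho$ to a unit sphere in a space of one more dimension by the map
\begin{equation}\label{eq:lift}
e_P=\Big(\frac{P-Z}{\rho},\sqrt{1-\frac{\|P-Z\|^2}{\rho^2}}\Big),\qquad\text{for which}\quad\langle e_P,e_Q\rangle\le1-\frac{\|P-Q\|^2}{2\rho^2}.
\end{equation}

\begin{Proposition}
\label{prop:ball}
Let $\cA\subset E_\chi$ be a cell of weight at least $t$, and let $\rank E_\chi\le r$. Assume that $\|P-Z\|^2\le S$ for all $P\in\cA$, where $Z\in E_\chi\otimes\RR$ and $S>0$. If $r=O(W)$ and $W\to\infty$, then
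$$\log\#\cA\le\max(0,(1-c)S-t)+rR(c)+o(W),$$
uniformly for $0\le c\le1/2$.
\end{Proposition}
\begin{Proof}
By Lemma \ref{lem:cells}, we can cut $\cA$ into $O(1+e^{(1-c)S-t})$ pieces in which distinct points satisfy $\|P-Q\|^2\ge2(1-c)S$. The map (\ref{eq:lift}), with $\rho^2=S$, turns each piece into a set of unit vectors with pairwise inner products at most $c$. Fix a large integer $J$, and let $c_1$ be the least multiple of $1/J$ exceeding $c$. Apply Lemma \ref{lem:kernel} with $c_1$, in dimension $\lceil r+1+W/J\rceil$. Only the diagonal terms in $(i)$ can be positive, so a piece has at most $\exp((R(c_1)+o(1))(r+2+W/J))$ points. Since $R$ is continuous and $J$ is arbitrary, the result follows.
\end{Proof}

\section{Counting Selmer elements}
\label{sec:selmer}

\begin{Theorem}
\label{thm:selmer}
Every elliptic curve (\ref{eq:weier}) satisfies $\#\Sel_2(E)\ll_\eps H^{23/8+\eps}$.
\end{Theorem}

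Since $23/(8\log2)=4.1477\ldots$, this has the following consequence.

\begin{Corollary}
\label{cor:rank}
We have $\rank E(\Q)\le4.148\log H+O(1)$.
\end{Corollary}

In this section $o(1)$ refers to $H\to\infty$. We identify $E^\chi[2]$ with $E[2]$. The Kummer homomorphism $\delta_\chi:E_\chi\to H^1(\Q,E[2])$ sends $P$ to the class of the cocycle $g\mapsto w^g-\chi(g)w$, where $2w=P$.

Suppose that $\chi$ is the character of $\Q(\sqrt a)$, where $a$ is an integer with $0<|a|\ll H^2$. At the primes not dividing $a\Delta$, the Selmer conditions for $E$ and $E^\chi$ both say that a class is unramified. At every place, $\#H^1(\Q_v,E[2])\le64$. Hence
\begin{equation}\label{eq:twist}
\#\Sel_2(E^\chi)=H^{o(1)}\,\#\Sel_2(E).
\end{equation}
Write $a_4=D^2a_4'$ and $a_6=D^3a_6'$ with $D$ as large as possible, and apply (\ref{eq:twist}) with $a=D$. We see that it is enough to prove the theorem for twist-minimal curves. For the rest of this section $E$ is twist-minimal.

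The first lemma is the classical minimisation and reduction of binary quartics, see \cite{BSD} and \cite{Cremona}.

\begin{Lemma}
\label{lem:small}
Each non-zero $\xi\in\Sel_2(E)$ equals $\delta_\chi(P)$ for some $\chi$ and some non-zero $P\in E_\chi$ such that:
\begin{itemize}
\item[(i)] $\den P\ll H^2$ and $\hh(P)\le2L+O(1)$.
\item[(ii)] $\chi$ is the character of $\Q(\sqrt a)$, where $a$ is an integer with $0<|a|\ll H^2$. Given $\den P$, there are only $H^{o(1)}$ possibilities for $a$.
\end{itemize}
\end{Lemma}
\begin{Proof}
The class $\xi$ is represented by a $2$-covering $y^2=F(x,z)$, where $F$ is an integral binary quartic with invariants $I=-48a_4$ and $J=-1728a_6$, see \cite{BSD} or (\cite{BS}, Theorem 3.5).

For some $M\in\SL_2(\C)$ we have $F=F_0\circ M$ with $F_0=\mu(x^4+z^4)+\nu x^2z^2$. The forms $I=12\mu^2+\nu^2$ and $J=72\mu^2\nu-2\nu^3$ have no common non-trivial zero, so $\mu,\nu\ll H^2$. Consider the four-group of M\"obius maps acting on the roots of $F$ by double transpositions. Its inverse image in $\SL_2(\C)$ acts irreducibly, preserves the Hermitian form $\mathbf u\mapsto|M\mathbf u|^2$, and is stable under complex conjugation. This Hermitian form of determinant $1$ is therefore real. By Minkowski's theorem it is $O(1)$ at some primitive vector of $\Z^2$. After a change of variables in $\SL_2(\Z)$ this vector is $(1,0)$. Write $F=ax^4+bx^3z+cx^2z^2+\cdots$. Evaluating $F$ and its Hessian at $(1,0)$, we get
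$$a\ll H^2,\qquad 3b^2-8ac\ll H^4.$$
We have $a\ne0$ because $\xi\ne0$.

Let $P\in E_\chi$ be the image of $(x,z,y)=(1,0,\sqrt a)$ under the covering map. Then $x(P)=(3b^2-8ac)/(48a)$, and $(i)$ follows from Lemma \ref{lem:local}. Identify the covering with $E$ over $\Qbar$ by taking a point with $y=0$ as origin. The covering map becomes multiplication by $2$, and $y\mapsto-y$ becomes $-1$. So $(1,0,\sqrt a)$ becomes a point $w$ with $2w=P$ for which $w^g-\chi(g)w$ is a cocycle representing $\xi$.

Finally, $48|a|=e\den P$ with $e=\gcd(48a,3b^2-8ac)$. A prime $p\ge5$ dividing $e$ divides $a$ and $b$, hence the discriminant of $F$, hence $\Delta$. Rankin's estimate gives $(ii)$.
\end{Proof}

The next lemma compares points on different twists.

\begin{Lemma}
\label{lem:gap}
There is an absolute constant $c_0$ with the following property. Let $\xi\in H^1(\Q,E[2])$, and let $q$ be a product of $j\ge0$ distinct odd primes. Then there are at most $4^jH^{o(1)}$ points $V$ such that, for some $\chi$,
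$$V\in E_\chi(q^2),\quad\delta_\chi(V)=\xi,\quad d(V,0)\le1,\quad\hh(V)\le2\log(Hq)-c_0.$$
\end{Lemma}
\begin{Proof}
Fix a cocycle $(\xi_g)$ representing $\xi$. For each $V$ we choose $\chi$ as in the statement, and a point $w$ with $2w=V$ and $w^g=\chi(g)w+\xi_g$ for all $g$. If $w$ and $w'$ are two such points, then
$$(w\pm w')^g=\chi(g)w\pm\chi'(g)w'.$$
In particular $w\pm w'\in E(K_p)$ for every $p$, where $K_p$ is the compositum of the quadratic extensions of $\Q_p$.

Fix one of these points $w_0$, and attach the following data to each $w$. For $p\mid\Delta$, take the coset of $w-w_0$ modulo $E^0(K_p)$. For $p\mid q$, take the point $U_p\in E[2]$ with $|x(w-U_p)|_p\ge p^2$. It exists because doubling is an automorphism of the formal group which preserves its filtration. Finally, take $U_\infty\in E[2]$ with $d(w,U_\infty)\le1/2$. By (\ref{eq:components}) there are $4^jH^{o(1)}$ possibilities for these data.

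Suppose that $w$ and $w'$ have the same data and that $V\ne\pm V'$. The points $w-w'$ and $w+w'=(w-w')+V'$ are non-zero. Both lie in $E^0(\Qbar_p)$ for all $p$, satisfy $|x|_p\ge p^2$ for $p\mid q$, and are within distance $1$ of $0$. Their conjugates are among $\pm w\pm w'$, and so have the same properties. Lemma \ref{lem:local} gives $\hh(w\pm w')\ge\log(Hq)-O(1)$. On the other hand,
$$\hh(w+w')+\hh(w-w')=\tfrac12\big(\hh(V)+\hh(V')\big)\le2\log(Hq)-c_0.$$
This is impossible if $c_0$ is large. So the data determine $V$ up to sign.
\end{Proof}

\begin{ProofOf}{Theorem \ref{thm:selmer}}
Write $N=\#\Sel_2(E)=H^\sigma$. There are $H^{O(1)}$ possibilities for $a$ and $x(P)$ in the proof of Lemma \ref{lem:small}, so $\sigma=O(1)$. Suppose that $\sigma\ge23/8$ for a sequence of curves with $H\to\infty$. We will count pairs of points in a common cell in two ways.

\medskip\noindent{\em Step 1: the cells.}
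Choose $(\chi,P)$ as in Lemma \ref{lem:small} for each non-zero class. For some $M\ll H^2$, at least $NH^{-o(1)}$ of these points have $M\le\den P<2M$. We keep only these, and put $Y=\max(1,H/\sqrt M)$. We sort them according to $m=\den P$, the integer $a$, the coset of $E_\chi(m)$, and an arc of length $1/Y$. This partitions them into cells of weight at least $2L$. Distinct classes give distinct points of a cell.

By Lemmas \ref{lem:local} $(iv)$, \ref{lem:cells} $(iii)$ and \ref{lem:small} $(ii)$, there are at most $YH^{o(1)}$ cells for each $m$. Since $MY^2\ll H^2$, there are at most $H^{2+o(1)}/Y$ in all. Discard the cells of less than half the average size. The remaining cells $\cA$ satisfy
\begin{equation}\label{eq:large}
\#\cA\ge H^{\sigma-2-o(1)},\qquad\sum_\cA(\#\cA)^2\ge NYH^{\sigma-2-o(1)}.
\end{equation}

Put $\kappa=\sigma/\log2$. By (\ref{eq:twist}) there is an integer $r=(\kappa+o(1))L$ which exceeds the ranks of all the groups $E_\chi$ that occur. All our points satisfy $\|P\|^2\le\rho^2$, where $\rho^2=4L+O(1)$. We map each cell to the unit sphere of $\RR^r$ by (\ref{eq:lift}), with $Z=0$. For distinct points $P,Q$ of a cell we write
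$$V=P-Q,\qquad\gamma(V)=1-\frac{\|V\|^2}{2\rho^2}.$$
Then $\langle e_P,e_Q\rangle\le\gamma(V)$. By Lemma \ref{lem:cells} $(i)$ we have $\gamma(V)\le\frac12+o(1)$ and $\den V\le H^{O(1)}$. Let $f$, $s$ and $k$ be given by Lemma \ref{lem:kernel} with $c=1/6$. We will use the values
\begin{equation}\label{eq:values}
R(1/6)<0.04222,\qquad R(1/7)<0.03247,\qquad\alpha(1/6)>0.00709.
\end{equation}

\medskip\noindent{\em Step 2: a lower bound.}
For a cell $\cA$, let $\cQ$ be the set of products of $1000$ distinct primes which lie in $[H^{0.00067},2H^{0.00067}]$ and do not divide $a\Delta$. Then $\#\cQ=H^{0.67+o(1)}$. Call a pair of distinct points $P,Q\in\cA$ {\em special} if $V\in E_\chi(q^2)$ for some $q\in\cQ$. Let
$$\Omega=\sum_\cA\ \sum_{(P,Q)\text{ special}}\max\big(0,f(\langle e_P,e_Q\rangle)\big).$$

Let $q\in\cQ$. The twist $E^\chi$ has good reduction at the primes dividing $q$, so $\cA$ meets $O(q)$ cosets of $E_\chi(q^2)$. We apply Lemma \ref{lem:kernel} $(i)$ in each coset, and then the Cauchy--Schwarz inequality. This gives
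$$\sum_{\substack{P,Q\in\cA\\P-Q\in E_\chi(q^2)}}f(\langle e_P,e_Q\rangle)\ge(\#\cA)^2H^{-0.67-\kappa R(1/6)-o(1)}.$$
The terms with $P=Q$ contribute $\#\cA$. This is negligible by (\ref{eq:large}), because $\sigma-2>0.69+\kappa R(1/6)$ for $\sigma\ge23/8$. Now sum over $q$. Each pair $P\ne Q$ occurs for $O(1)$ values of $q$, since $\den V\le H^{O(1)}$. Summing over the cells, we obtain
\begin{equation}\label{eq:lower}
\Omega\ge NYH^{\sigma-2-\kappa R(1/6)-o(1)}.
\end{equation}

\medskip\noindent{\em Step 3: an upper bound.}
Only pairs with $s\le\gamma(V)\le\frac12+o(1)$ contribute to $\Omega$. We cut this range into $O(L)$ intervals of length $1/L$, and consider the special pairs with $\gamma(V)=\gamma+O(1/L)$. There are four factors to estimate.

First we count the points $V$. We have $\hh(V)=4(1-\gamma)L+O(1)$ and $1-2\gamma\le\frac23+o(1)$. So if $V\in E_\chi(q^2)$ with $q\in\cQ$, then $q$ has a divisor $q'$ with
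$$\hh(V)\le2\log(Hq')-c_0,\qquad q'\le H^{1.001-2\gamma+o(1)}.$$
Moreover $d(V,0)\le1$, and $\delta_\chi(V)=\delta_\chi(P)-\delta_\chi(Q)$ lies in $\Sel_2(E)$. We apply Lemma \ref{lem:gap} to each class and each $q'$. It shows that there are at most $NH^{1.001-2\gamma+o(1)}$ points $V$, over all cells together.

Secondly, a given $V$ arises from at most $YH^{o(1)}$ cells. Indeed $V$ has positive height, so it determines $\chi$, and $m$ must divide $\den V$.

Thirdly, if $P-Q=V$, then the parallelogram law gives
$$\|P-V/2\|^2\le\rho^2-\tfrac14\|V\|^2=2(1+\gamma)L+O(1).$$
Apply Proposition \ref{prop:ball} with $t=2L$ and $c=1/7$, and recall that $\gamma\ge\frac16-o(1)$. We find that a cell contains at most $H^{(12\gamma-2)/7+\kappa R(1/7)+o(1)}$ pairs with difference $V$.

Finally, by Lemma \ref{lem:kernel} $(ii)$, each pair contributes at most
$$\gamma(V)^{2k-4}=H^{2\kappa\alpha(1/6)\log\gamma+o(1)}.$$

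\medskip\noindent{\em Step 4: comparison.}
We multiply the four estimates and compare with (\ref{eq:lower}). Using (\ref{eq:values}), we find some $\gamma$ with $\frac16-o(1)\le\gamma\le\frac12+o(1)$ for which
$$\sigma\le2.001+\frac{5-2\gamma}{7}+\frac{\sigma}{\log2}\,(0.07469+0.01418\log\gamma)+o(1).$$
The coefficient of $\sigma$ on the right lies between $0$ and $1$. So the inequality remains true when $\sigma$ is replaced by $23/8$, and we get
$$2.875\le2.001+\frac{5-2\gamma}{7}+0.30982+0.0588\log\gamma+o(1).$$
The right hand side is largest at $\gamma=0.2058$, where it is less than $2.874+o(1)$. This contradiction proves the theorem.
\end{ProofOf}

\section{Counting rational points}
\label{sec:points}

We can now state our main result.

\begin{Theorem}
\label{thm:points}
Let $C$ be a smooth projective curve of genus one and degree $n$ over $\Q$, and let $B\ge1$.
\begin{itemize}
\item[(i)] If $C\subset\PP^2$ is a cubic, then $N(C,B)\ll B^{0.507}$.
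\item[(ii)] If $C\subset\PP^3$ is an intersection of two quadrics, then $N(C,B)\ll B^{0.377}$.
\item[(iii)] In all cases, $N(C,B)\ll B^{1.7/n}$.
\end{itemize}
The implied constants depend only on $n$.
\end{Theorem}

The rest of this section prepares for the use of Proposition \ref{prop:ball}. Let $C\subset\PP^{n-1}$ be a genus one normal curve. We put $b=\log B$, and assume that $B$ is large and that $N(C,B)\ge B^{1/n}$. From now on implied constants depend only on $n$, and $o(1)$ refers to $B\to\infty$, uniformly in $C$.

If $T\in E(\Q)$ is non-zero, then the Riemann--Roch space of the divisor $(n-1)(0)+(T)$ has a standard basis $f_1,\ldots,f_n$. It consists of the first $n-1$ of the monomials $1,x,y,x^2,xy,\ldots$, followed by $(y+y(T))/(x-x(T))$.

\begin{Lemma}
\label{lem:model}
There are a quasi-minimal curve $E$, a non-zero point $T\in E(\Q)$ and a matrix $A\in\GL_n(\Q)$ such that the functions $x_i=\sum_jA_{ij}f_j$ define an isomorphism $(x_1:\cdots:x_n):E\to C$. The numbers $a_4$, $a_6$, $x(T)$, $y(T)$ and $A_{ij}$ have height at most $B^{O(1)}$.
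\end{Lemma}
\begin{Proof}
At most $n^2$ points $O\in C$ have the property that $n(O)$ is a hyperplane section. Choose a rational point $O$ of height at most $B$ without this property. Taking $O$ as the origin, the Riemann--Roch theorem provides $E$, $T$ and $A$. It remains to bound the heights.

The curve $C$ is cut out by the cubic forms vanishing on it. By B\'ezout's theorem, these are the cubic forms vanishing at any $3n+1$ of its points. So this space of forms has height $B^{O(1)}$ as a point of a Grassmannian. The pairs $(C,O)$ form a constructible subset, defined over $\Q$, of the product of this Grassmannian with $\PP^{n-1}$. The data $(a_4,a_6,T,A)$ exist over the residue field of each point of this subset. By noetherian induction, there is a finite stratification, depending only on $n$, such that these data are given by regular functions on each stratum. Their values at $(C,O)$ have height $B^{O(1)}$. This stays true when we rescale the Weierstrass equation to be integral and quasi-minimal.
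\end{Proof}

We identify $C$ with $E$, and let $\cA_0\subset E(\Q)$ be the set counted by $N(C,B)$. Applying $A^{-1}$ shows that $x(P)$ has height $B^{O(1)}$ for non-zero $P\in\cA_0$. Hence $\hh(P)\ll b$ on $\cA_0$, by Lemma \ref{lem:local}.

Let $\cV$ consist of the real place, the primes dividing $\Delta\den T$, and the primes $p$ with $A\notin\GL_n(\Z_p)$. The product of the primes in $\cV$ is at most $B^{O(1)}$. We put $\Lambda=\sum_{v\in\cV}\lambda_v$.

\begin{Lemma}
\label{lem:det}
Let $P_1,\ldots,P_n\in\cA_0\setminus\{0,T\}$ be distinct points with $\sum_jP_j\ne T$. Then
$$\frac n2\sum_j\|P_j-T/n\|^2\le nb+\sum_{i<j}\Lambda(P_i-P_j)+\Lambda\Big(\sum_jP_j-T\Big)+O(1).$$
\end{Lemma}
\begin{Proof}
For $P\ne0,T$, put
$$\mu_v(P)=(n-1)\lambda_v(P)+\lambda_v(P-T),\qquad\phi_v(P)=\log\max_i|x_i(P)|_v-\mu_v(P).$$
The function $D=\det(x_i(P_j))$ on $E^n$ is the classical determinant of Frobenius and Stickelberger. It has polar divisor $(n-1)(0)+(T)$ in each variable. Its zeros are simple and lie along $P_i=P_j$ and $\sum_jP_j=T$. Up to additive constants, N\'eron functions are additive in the divisor, are compatible with homomorphisms and translations, and equal $-\log|F|_v$ for the divisor of a function $F$, see (\cite{Lang}, Chapter 11, \S1). Hence there are constants $c_v$ with
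\begin{equation}\label{eq:det}
\log|D|_v=c_v+\sum_j\mu_v(P_j)-\sum_{i<j}\lambda_v(P_i-P_j)-\lambda_v\Big(\sum_jP_j-T\Big).
\end{equation}
For $p\notin\cV$, the curve has good reduction and the $x_i$ reduce to a basis of the corresponding Riemann--Roch space modulo $p$. So $\phi_p=0$ and $c_p=0$.

Sum (\ref{eq:det}) over all places and expand the quadratic form $\hh$. This gives $\sum_{v\in\cV}c_v=-(n-1)\hh(T)$. In the same way, for $P\in\cA_0\setminus\{0,T\}$,
$$\sum_{v\in\cV}\phi_v(P)\le b-(n-1)\hh(P)-\hh(P-T)=b-\frac n2\|P-T/n\|^2-\frac{n-1}{n}\hh(T).$$
Now $|D|_v\le\prod_j\max_i|x_i(P_j)|_v$, with an extra factor $n!$ at the real place. Inserting this in (\ref{eq:det}) and summing over $v\in\cV$, we get
$$\sum_j\sum_{v\in\cV}\phi_v(P_j)\ge-(n-1)\hh(T)-\sum_{i<j}\Lambda(P_i-P_j)-\Lambda\Big(\sum_jP_j-T\Big)-O(1).$$
The last two inequalities prove the lemma.
\end{Proof}

If the equations of $C$ are far from minimal, then the points of $\cA_0$ may be very close together at the places of $\cV$, and the terms $\Lambda$ may be large. In that case, however, the points lie in a cell of large weight. We put $\beta=(n-2)/n^2$.

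\begin{Proposition}
\label{prop:radius}
Fix a sufficiently small $\eta>0$. For large $B$ there is a cell $\cA\subset\cA_0$ of weight $t$, with $L\le t\ll b$ and $\#\cA\ge N(C,B)B^{-O(\eta)}$, such that
$$\|P-T/n\|^2\le\frac{2b}{n}+(1-\beta)t+2\eta b\qquad\text{for all }P\in\cA.$$
\end{Proposition}
\begin{Proof}
Consider the cells contained in $\cA_0$ which have at least two points. Their weights are $O(b)$, by Lemma \ref{lem:cells} $(i)$. Choose such a cell $\cA_1$, of weight $t$, for which $e^{\eta t}\#\cA_1$ is at least half its supremum. The set $\cA_0$ is a union of $B^{o(1)}$ cells of type $(1,1)$. Therefore
$$\#\cA_1\ge N(C,B)B^{-O(\eta)}\ge B^{1/(2n)}.$$

Let $Q\in E(\Q)$. We say that $P\in\cA_0$ is {\em close to $Q$} if $P=Q$ or $\Lambda(P-Q)>t+\eta b$. We claim that only $o(\#\cA_1)$ points are close to $Q$, uniformly in $Q$.

Let $P\ne Q$ be close to $Q$. By Lemma \ref{lem:local} $(i)$ and $(iii)$, there are a divisor $m$ of $\den(P-Q)$ composed of primes in $\cV$, and a power of two $Y$ with $1\le Y\le\max(1,1/d(P,Q))$, such that
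$$\log(HY\sqrt m)\ge t+\eta b/2.$$
Removing prime factors from $m$ and $Y$ one at a time, we may assume that $m,Y\le B^{O(1)}$. There are $B^{o(1)}$ such pairs $(m,Y)$. For each of them, the points $P$ in question lie in $B^{o(1)}$ cells of type $(m,Y)$, by Lemmas \ref{lem:local} $(iv)$ and \ref{lem:cells} $(iii)$. By the choice of $\cA_1$, each of these cells contains at most $\max(1,2B^{-\eta^2/2}\#\cA_1)$ points of $\cA_0$. This proves the claim.

Let $\cA$ be the set of points of $\cA_1$ satisfying the inequality in the statement. Suppose that $\#\cA<\frac12\#\cA_1$. By the claim we can choose $P_1,\ldots,P_n\in\cA_1\setminus(\cA\cup\{0,T\})$ in turn, so that $P_j$ is not close to $P_i$ for $i<j$, and $P_n$ is not close to $T-P_1-\cdots-P_{n-1}$. Since $\binom n2+1=\frac12n^2(1-\beta)$, Lemma \ref{lem:det} gives
$$\frac1n\sum_j\|P_j-T/n\|^2\le\frac{2b}{n}+(1-\beta)(t+\eta b)+O(1).$$
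So some $P_j$ lies in $\cA$, a contradiction. Hence $\#\cA\ge\frac12\#\cA_1$.
\end{Proof}

\section{Proof of Theorem \ref{thm:points}}
\label{sec:proof}

We begin with an elementary property of the function $R$.

\begin{Lemma}
\label{lem:monotone}
The function $R(c)(1-c)/c$ is increasing for $0<c\le1/4$.
\end{Lemma}
\begin{Proof}
We have $d\log\alpha/d\log c=(1+\sqrt{1-c^2})/(1-c^2)\ge2$. Put $\ell=\log(1+1/\alpha)$, which exceeds $4$ in this range. Then $R=\log(1+\alpha)+\alpha\ell$ and $dR/d\alpha=\ell$, so $d\log R/d\log\alpha\ge\ell/(1+\ell)>4/5$. Therefore $d\log R/d\log c>8/5>1/(1-c)$, as required.
\end{Proof}

\begin{Proposition}
\label{prop:exponent}
Let $n\ge3$ and $0<c\le1/4$, and assume that
\begin{equation}\label{eq:condition}
4.148\,R(c)\le c+(1-c)\beta.
\end{equation}
Then $N(C,B)\ll_{n,c,\eps}B^{2(1-c)/n+\eps}$ for every genus one normal curve $C$ of degree $n$.
\end{Proposition}
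\begin{Proof}
We may assume that $B$ is large and $N(C,B)\ge B^{1/n}$. Take $\cA$ and $t$ as in Proposition \ref{prop:radius}, and put
$$u=2b/n+2\eta b,\qquad S=u+(1-\beta)t.$$
Since $\eta$ is arbitrarily small, it is enough to show that $\log\#\cA\le(1-c)u+o(b)$. By Corollary \ref{cor:rank}, the rank of $E(\Q)$ is at most $4.148\,t+O(1)$, which is $O(b)$.

Assume first that $(1-c)S\ge t$. Proposition \ref{prop:ball} and (\ref{eq:condition}) give
\begin{align*}
\log\#\cA&\le(1-c)u+t\big((1-c)(1-\beta)-1+4.148\,R(c)\big)+o(b)\\
&\le(1-c)u+o(b).
\end{align*}

Now assume that $(1-c)S<t$. We apply Proposition \ref{prop:ball} with $c'=\max(0,1-t/S)$, which is less than $c$, and get $\log\#\cA\le4.148\,R(c')t+o(b)$. If $c'=0$ we are done. Otherwise $u=t(c'/(1-c')+\beta)$. By Lemma \ref{lem:monotone} and (\ref{eq:condition}),
$$4.148\,R(c')\le\frac{c'(1-c)}{c(1-c')}\big(c+(1-c)\beta\big)\le(1-c)\Big(\frac{c'}{1-c'}+\beta\Big).$$
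So again $\log\#\cA\le(1-c)u+o(b)$.
\end{Proof}

\begin{ProofOf}{Theorem \ref{thm:points}}
Condition (\ref{eq:condition}) holds for the values of $c$ in the following table.

\begin{center}
\begin{tabular}{|c||c|c|c|c|c|}
\hline
$n$&$c$&$R(c)$&$4.148\,R(c)$&$c+(1-c)\beta$&$2(1-c)/n$\\
\hline\hline
$3$&$0.2396$&$<0.07812$&$<0.32405$&$>0.32408$&$<0.507$\\
\hline
$4$&$0.2465$&$<0.08196$&$<0.33998$&$>0.3406$&$<0.377$\\
\hline
any&$0.151$&$<0.03569$&$<0.1481$&$>0.151$&$<1.7/n$\\
\hline
\end{tabular}
\end{center}

Proposition \ref{prop:exponent} now gives $(i)$ and $(ii)$, and it gives $(iii)$ for genus one normal curves.

Let $C$ be any smooth curve of genus one and degree $n$. The forms of degree $n$ surject onto $H^0(C,\mathcal O_C(n))$, see \cite{GLP}. So some $n^2$ monomials of degree $n$ form a basis of this space. They embed $C$ as a genus one normal curve $C'$ of degree $n^2$, and they send points of height at most $B$ to points of height at most $B^n$. Hence $N(C,B)\le N(C',B^n)\ll B^{1.7/n}$.
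\end{ProofOf}

\footnotesize
\begin{thebibliography}{99}

\bibitem{BS} M. Bhargava and A. Shankar. Binary quartic forms having bounded invariants, and the boundedness of the average rank of elliptic curves. {\em Ann. of Math.}, 181:191--242, 2015.

\bibitem{BST} M. Bhargava, A. Shankar, T. Taniguchi, F. Thorne, J. Tsimerman, and Y. Zhao. Bounds on $2$-torsion in class groups of number fields and integral points on elliptic curves. {\em J. Amer. Math. Soc.}, 33:1087--1099, 2020.

\bibitem{BSD} B. J. Birch and H. P. F. Swinnerton-Dyer. Notes on elliptic curves I. {\em J. Reine Angew. Math.}, 212:7--25, 1963.

\bibitem{BP} E. Bombieri and J. Pila. The number of integral points on arcs and ovals. {\em Duke Math. J.}, 59:337--357, 1989.

\bibitem{Cremona} J. E. Cremona. Reduction of binary cubic and quartic forms. {\em LMS J. Comput. Math.}, 2, 1999.

\bibitem{EV} J. Ellenberg and A. Venkatesh. On uniform bounds for rational points on nonrational curves. {\em Int. Math. Res. Not.}, (35):2163--2181, 2005.

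\bibitem{GLP} L. Gruson, R. Lazarsfeld, and C. Peskine. On a theorem of Castelnuovo, and the equations defining space curves. {\em Invent. Math.}, 72:491--506, 1983.

\bibitem{HB98} D. R. Heath-Brown. Counting rational points on cubic surfaces. {\em Ast\'erisque}, 251:13--30, 1998.

\bibitem{HB02} D. R. Heath-Brown. The density of rational points on curves and surfaces. {\em Ann. of Math.}, 155:553--595, 2002.

\bibitem{HBT} D. R. Heath-Brown and D. Testa. Counting rational points on cubic curves. {\em Sci. China Math.}, 53:2259--2268, 2010.

\bibitem{HV} H. A. Helfgott and A. Venkatesh. Integral points on elliptic curves and $3$-torsion in class groups. {\em J. Amer. Math. Soc.}, 19:527--550, 2006.

\bibitem{HS} M. Hindry and J. H. Silverman. The canonical height and integral points on elliptic curves. {\em Invent. Math.}, 93:419--450, 1988.

\bibitem{KL} G. A. Kabatiansky and V. I. Levenshtein. Bounds for packings on a sphere and in space. {\em Problems Inform. Transmission}, 14:1--17, 1978.

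\bibitem{Lang} S. Lang. {\em Fundamentals of Diophantine Geometry}. Springer, 1983.

\bibitem{Salmon} A. Salmon. The rate of the Delsarte bound for binary codes and spheres. arXiv:2610.21263, 2026.

\bibitem{Sil} J. H. Silverman. {\em Advanced Topics in the Arithmetic of Elliptic Curves}. GTM 151, Springer, 1994.

\bibitem{Tran} M. H. Tran. Uniform bounds for rational points on complete intersections of two quadric surfaces. arXiv:1703.06524, 2017.

\end{thebibliography}

\end{document}
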